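\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\He}{\mathbb H}
\newcommand{\ep}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\qed}{\hfill$\square$\par\medbreak}

\title{Optimal Euclidean regularity for the subelliptic\\
$p$-Laplace equation in step two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Solutions to the $p$-Laplace equation built upon H\"ormander vector fields of
step two are shown to be locally Lipschitz continuous in the Euclidean sense,
for every $p\in(1,\infty)$. In particular, the vertical derivative of a
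$p$-harmonic function in a Heisenberg group is locally bounded. This cannot be
improved in the H\"older scale: for every $p\ge3$, a $p$-harmonic function in
the first Heisenberg group is exhibited whose vertical derivative is not
H\"older continuous. Square integrability of the horizontal Hessian is also
derived. For two vector fields, and hence in the first Heisenberg group, it
holds with no restriction on $p$.
\end{abstract}

\section{Introduction}\label{intro}

This paper deals with the regularity, in the ordinary Euclidean sense, of weak
solutions to the equation
\begin{equation}\label{eq}
\sum_{j=1}^d X_j^*\big(|Xu|^{p-2}X_ju\big)=0\qquad\hbox{in $\Omega$.}
\end{equation}
Here $1<p<\infty$, $\Omega$ is an open set in $\R^n$ with $n\ge2$, and
$X_1,\dots,X_d$ are smooth vector fields in $\Omega$, with formal adjoints
$X_j^*$. The vector $Xu=(X_1u,\dots,X_du)$ is the horizontal gradient of $u$.
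We assume H\"ormander's condition of step two:
\begin{equation}\label{step2}
\hbox{the fields $X_i$ and $[X_i,X_j]$, $1\le i,j\le d$, span $\R^n$ at every
point of $\Omega$.}
\end{equation}
The model case is the Heisenberg group $\He^k$, where $d=2k$ and $n=2k+1$. In
$\He^1$, with coordinates $(x,y,t)$,
\begin{equation}\label{heis}
X_1=\partial_x-\tfrac y2\,\partial_t,\qquad
X_2=\partial_y+\tfrac x2\,\partial_t,\qquad T=[X_1,X_2]=\partial_t .
\end{equation}
Weak solutions to \eqref{eq}, also called $p$-harmonic functions, are defined
in Section \ref{local}.

If $p=2$, solutions are smooth \cite{Ho}. If the fields are the coordinate
derivatives, solutions are of class $C^{1,\alpha}$ for every $p$
\cite{Ur,To}. In the subelliptic setting the energy only controls $Xu$, and a
basic problem is whether the derivatives in the missing directions, such as the
vertical derivative $Tu$, exist and are bounded. We answer this question in the
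affirmative, for every $p$ and every system of step two. We also show that the
next step fails: the Euclidean gradient need not be H\"older continuous, even
in $\He^1$.

The horizontal theory is well developed. After the results of \cite{Ca} on
equations with quadratic growth, and those of \cite{MaMi,MZZ} for restricted
ranges of $p$, the boundedness and the H\"older continuity of $Xu$ in $\He^k$
were established for every $p$ in \cite{Zh,MuZh}; see also \cite{Ri}. They were
extended to contact manifolds in \cite{CCLO}, and to systems of step two in
\cite{CiMu}.

Much less is known about $Tu$. It belongs to $L^p_{\rm loc}$ if $1<p<4$
\cite{Do}, and to $L^q_{\rm loc}$ for every finite $q$ if $2\le p<4$
\cite{MZZ}. Bounds in $L^\infty$ are available for the nondegenerate equation,
where $|Xu|^2$ is replaced by $\mu^2+|Xu|^2$, but they deteriorate as
$\mu\to0$ \cite{MaMi,MZZ}. The estimates for $Tu$ in \cite{Zh} hold for every
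$p$, but they carry a power of $|Xu|$ as a weight, which vanishes at critical
points when $p$ is large. To the best of our knowledge, the boundedness of $Tu$
was not known for the degenerate equation, and for $p>4$ it was not even known
that $Tu$ is a function. The same threshold affects second-order regularity.
The horizontal Hessian of a $p$-harmonic function in $\He^1$ was proved to be
locally square integrable for $p$ in an interval around $2$ in \cite{DoMa},
and for $1<p\le4$ in \cite{LPZ}. We remove the upper bound on $p$.

Our approach rests on an idea of Cianchi and Maz'ya
\cite[Lemma 3.1]{CiMa2}, see also \cite{CiMa1} and the developments in
\cite{ACCFM,GuMo}. They bound the whole weighted Hessian pointwise by the
$p$-Laplacian, up to an exact divergence. We establish an inequality of this
kind for non-commuting fields, with a weight slightly more singular than
$|Xu|^{p-2}$. By \eqref{step2}, the horizontal Hessian controls the missing
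derivatives. The inequality therefore prevents $|Xu|$ from being small on a
large part of the set where $|\nabla u|$ is large. This is enough to run
Moser's iteration for $\nabla u$ in the degenerate linearized equation,
although no doubling property of its weight is at our disposal.

Other ingredients have precedents as well. In the Euclidean case, Damascelli
and Sciunzi \cite{DaSc} obtained a weighted Sobolev inequality for the
linearized operator from second-order estimates with singular weights and the
positivity of the right-hand side. Here the missing derivatives play the role
of that right-hand side. The Riemannian regularization and the Caccioppoli
inequality that we use are standard tools, see \cite{Zh,CCLO,CiMu}. None of the
subelliptic gradient bounds quoted above enters our proofs.

\section{Main results}\label{main}

In what follows $\nabla$ is the Euclidean gradient, and $B_R$, $B_{2R}$ are
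concentric Euclidean balls.

\begin{theorem}\label{lip} {\rm\bf [Euclidean Lipschitz estimate]}
Assume \eqref{step2}, and let $1<p<\infty$. Every weak solution $u$ to
\eqref{eq} is locally Lipschitz continuous in $\Omega$ with respect to the
Euclidean distance. Moreover, for every ball $B_{2R}\subset\subset\Omega$,
\begin{equation}\label{lip1}
\|\nabla u\|_{L^\infty(B_R)}\le C\,\|Xu\|_{L^p(B_{2R})},
\end{equation}
where $C$ depends only on $p$, on the ball and on the vector fields.
\end{theorem}

In groups the estimate takes a scale invariant form. Let $\mathbb G$ be a
Carnot group of step two, in exponential coordinates. Let $X_1,\dots,X_d$ be a
left invariant basis of its first layer, let $Tu$ be the vector of the
derivatives of $u$ along a left invariant basis of the second layer, and let
$D_r$, $D_{2r}$ be concentric Carnot--Carath\'eodory balls.

\begin{corollary}\label{carnot} {\rm\bf [Estimate in Carnot groups]}
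Let $1<p<\infty$. There exists a constant $C=C(\mathbb G,p)$ such that, if $u$
is $p$-harmonic in a neighborhood of $\overline{D_{2r}}$, then
\begin{equation}\label{carnot1}
\|Xu\|_{L^\infty(D_r)}+r\,\|Tu\|_{L^\infty(D_r)}
\le C\bigg(\frac1{|D_{2r}|}\int_{D_{2r}}|Xu|^p\,dx\bigg)^{\frac1p}.
\end{equation}
If $u$ is $p$-harmonic in $\mathbb G$ and $\sup_{D_r}|u|=o(r^2)$ as
$r\to\infty$, then $Tu=0$.
\end{corollary}

The growth condition in the last assertion is sharp, since $t+\frac{xy}2$ is
$p$-harmonic in $\He^1$ for every $p$.

The next result concerns the horizontal Hessian $X^2u=(X_iX_ju)$.

\begin{theorem}\label{second} {\rm\bf [Second-order estimate]}
Assume \eqref{step2}. Let $1<p<\infty$ be such that
\begin{equation}\label{range}
(d-2)(p-3)<2 .
\end{equation}
If $u$ is a weak solution to \eqref{eq}, then $X^2u\in L^2_{\rm loc}(\Omega)$,
and
\begin{equation}\label{second1}
\|X^2u\|_{L^2(B_R)}\le C\,\|Xu\|_{L^p(B_{2R})}
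\end{equation}
for every ball $B_{2R}\subset\subset\Omega$, with $C$ as in Theorem \ref{lip}.
\end{theorem}

\begin{remark}{\rm
If $d=2$, condition \eqref{range} is void. Thus every $p>1$ is admissible in
$\He^1$ and in the Grushin plane. If $d\ge3$, it reads $p<3+\frac2{d-2}$. This
is the classical range for $p$-harmonic functions in $\R^d$ \cite{MaWe,DPZZ},
and it was reached in $\He^k$, $k\ge2$, in \cite{LPZ}. We do not claim that it
is optimal for $d\ge3$; see \cite{Ki} for recent progress on the weighted
Euclidean estimates.}
\end{remark}

Finally, Lipschitz continuity cannot be replaced by $C^{1,\alpha}$ regularity
in Theorem \ref{lip}.

\begin{theorem}\label{counter} {\rm\bf [Failure of $C^{1,\alpha}$ regularity]}
For every $p\ge3$ there exists a $p$-harmonic function in the open set
$\{|x|<1\}\subset\He^1$ whose vertical derivative is not H\"older continuous,
with any exponent, in any neighborhood of the origin.
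\end{theorem}

\begin{remark}{\rm
Theorem \ref{counter} includes the conformal exponent $p=4$. It should be
compared with the H\"older continuity of $Xu$, which holds for every $p$. We do
not decide whether $Tu$ is always continuous, nor whether it is H\"older
continuous when $p<3$ and $p\ne2$. Vector fields of higher step are not covered
by our method.}
\end{remark}

\section{Key inequalities}\label{key}

In this section we prove a priori estimates for smooth solutions to a
regularized equation. They are collected in Theorem \ref{apriori}. A ball
$B_{2R}\subset\subset\Omega$ is fixed, and repeated indices are summed. The
letters $c$ and $C$ denote positive constants depending only on $p$, on this
ball and on $X_1,\dots,X_d$.

Given $\mu\in(0,1)$, set $\ep=\mu^p$ and
$$
(Y_1,\dots,Y_{d+n})=(X_1,\dots,X_d,\ep\partial_1,\dots,\ep\partial_n).
$$
The coefficients of these fields, and their derivatives, are bounded in
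$B_{2R}$ independently of $\mu$. Let $b_j=\dv Y_j$ and
$\dv_YF=Y_jF_j+b_jF_j$, so that
$\int\varphi\dv_YF\,dx=-\int F\cdot Y\varphi\,dx$ for test functions
$\varphi$. With a function $v\in C^\infty(B_{2R})$ we associate
\begin{equation}\label{notation}
\begin{gathered}
U=Yv,\qquad w=(\mu^2+|U|^2)^{\frac12},\qquad V=w^{p-2}U,\qquad P=(Y_iU_j),\\
G=(\mu^2+|\nabla v|^2)^{\frac12},\qquad
H=\Big(\sum_{j,k}(Y_j\partial_kv)^2\Big)^{\frac12}.
\end{gathered}
\end{equation}
The regularized equation is
\begin{equation}\label{reg}
\dv_YV=0\qquad\hbox{in $B_{2R}$.}
\end{equation}

\begin{theorem}\label{apriori}
Assume \eqref{step2}, and let $1<p<\infty$. Let $v\in C^\infty(B_{2R})$ be a
solution to \eqref{reg} with $w\in L^p(B_{2R})$.
\\ (i) There exists a constant $C$, independent of $\mu$, such that
\begin{equation}\label{ap1}
\sup_{B_{3R/2}}G^p+\int_{B_{3R/2}}w^{p-2}H^2\,dx\le C\int_{B_{2R}}w^p\,dx .
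\end{equation}
(ii) If \eqref{range} holds, then there exists a constant $C$, independent of
$\mu$, such that
\begin{equation}\label{ap2}
\int_{B_R}|X^2v|^2\,dx\le C\int_{B_{3R/2}}\big(G^2+\ep^2H^2\big)\,dx .
\end{equation}
\end{theorem}

We first record some elementary facts. The symmetric matrix
$A=I+(p-2)w^{-2}\,U\otimes U$ has its eigenvalues between
$\lambda=\min\{1,p-1\}$ and $\Lambda=\max\{1,p-1\}$. For every vector field
$Z$,
\begin{equation}\label{chain}
ZV=w^{p-2}A\,ZU .
\end{equation}
Clearly,
\begin{equation}\label{el1}
w\le CG,\qquad |YG|\le H,\qquad |Yw|\le|P| .
\end{equation}
Since $\partial_kU_j=Y_j\partial_kv+[\partial_k,Y_j]v$, we also have that
\begin{equation}\label{el2}
|P|+|\nabla U|\le C(H+G),\qquad |V|+|\nabla V|\le Cw^{p-2}(H+G).
\end{equation}
By \eqref{step2} and a partition of unity, there exist smooth functions
$\alpha_{ki}$ and $\beta_{kij}$ in $\Omega$ such that
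\begin{equation}\label{span}
\partial_k=\alpha_{ki}X_i+\beta_{kij}(X_iX_j-X_jX_i)\qquad
\hbox{for $k=1,\dots,n$.}
\end{equation}
As $\mu\le w$, it follows that
\begin{equation}\label{el3}
G\le C\big(w+|P|\big).
\end{equation}

The core of the argument is the following pointwise inequality.

\begin{lemma}\label{pointwise}
For every $v\in C^\infty(B_{2R})$, the field $F=w^{p-1}A\,Yw$ satisfies
\begin{equation}\label{identity}
Y_jF_j=w^{p-2}A\,Y_jU\cdot Y_jU+U_kY_k(Y_jV_j)
+U_k[Y_j,Y_k]V_j+V_kY_j[Y_j,Y_k]v .
\end{equation}
Set $\delta=\frac\lambda{2\Lambda}\in(0,\frac12]$. If $v$ solves \eqref{reg},
then
\begin{equation}\label{point}
\tfrac\lambda2\,w^{p-2-\delta}|P|^2\le
\dv_Y\big(w^{-\delta}F\big)+Cw^{p-1-\delta}(H+G).
\end{equation}
\end{lemma}

\noindent{\bf Proof}. One has that $U_kY_kU_l=w\,Y_lw+U_k[Y_k,Y_l]v$. By
antisymmetry, the vector with components $U_k[Y_k,Y_l]v$ is orthogonal to $U$,
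and hence is left unchanged by $A$. Therefore \eqref{chain} yields
$U_kY_kV_j=F_j+V_k[Y_k,Y_j]v$, namely
$$
F_j=U_kY_kV_j+V_k[Y_j,Y_k]v .
$$
Apply $Y_j$, and recall that $[Y_j,Y_k]v=Y_jU_k-Y_kU_j$. We obtain
$$
Y_jF_j=Y_jU_k\,Y_kV_j+U_kY_jY_kV_j+Y_jV_k\,(Y_jU_k-Y_kU_j)+V_kY_j[Y_j,Y_k]v .
$$
The sums $Y_jU_k\,Y_kV_j$ and $Y_jV_k\,Y_kU_j$ agree, as is seen by exchanging
$j$ and $k$, and so they cancel. Moreover,
$Y_jV_k\,Y_jU_k=w^{p-2}A\,Y_jU\cdot Y_jU$ by \eqref{chain}, and
$Y_jY_k=Y_kY_j+[Y_j,Y_k]$. Identity \eqref{identity} follows.

Assume now that $Y_jV_j=-b_jV_j$. The first term on the right-hand side of
\eqref{identity} is at least $\lambda w^{p-2}|P|^2$. The second and the third
ones are bounded in absolute value by $Cw(|V|+|\nabla V|)$, and the fourth one
by $C|V|(H+G)$. Also, $|b_jF_j|\le Cw^{p-1}|P|$. Hence, by \eqref{el2},
$$
\dv_YF\ge\lambda w^{p-2}|P|^2-Cw^{p-1}(H+G).
$$
Finally,
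$$
\dv_Y(w^{-\delta}F)=w^{-\delta}\dv_YF-\delta\,w^{p-2-\delta}A\,Yw\cdot Yw,
$$
and $\delta A\,Yw\cdot Yw\le\delta\Lambda|P|^2=\frac\lambda2|P|^2$. This proves
\eqref{point}. \qed

\begin{remark}{\rm
For the coordinate fields, multiplying \eqref{identity} by $w^{p-2}$, instead
of $w^{-\delta}$, leads to the identity behind the scalar case of
\cite[Lemma 3.1]{CiMa2}. What matters here is that the commutators do not spoil
the coercive term. They only produce errors containing the factor $w^{p-1}$
rather than $w^{p-2}$, and this leaves room for the weight $w^{-\delta}$.}
\end{remark}

H\"ormander's subelliptic estimate \cite{Ho} states that
$\|\psi\|_{H^\sigma(\R^n)}\le C(\|X\psi\|_{L^2}+\|\psi\|_{L^2})$ for some
$\sigma>0$ and every $\psi\in C^\infty_0(B_{2R})$. Together with the fractional
Sobolev embedding, it gives the next lemma.

\begin{lemma}\label{sobolev}
There exist $\chi>1$ and $C>0$ such that
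\begin{equation}\label{sob}
\bigg(\int|\psi|^{2\chi}\,dx\bigg)^{\frac1\chi}\le
C\int\big(|X\psi|^2+\psi^2\big)\,dx\qquad
\hbox{for every $\psi\in C^1_0(B_{2R})$.}
\end{equation}
\end{lemma}

Part (ii) of Theorem \ref{apriori} also requires a form of the algebraic
inequality of Cordes type used in \cite{MaWe,DPZZ,LPZ}.

\begin{lemma}\label{cordes}
Assume \eqref{range}. There exist positive constants $c$ and $C$, depending on
$d$ and $p$, such that
\begin{equation}\label{cord}
c|Q|^2\le\tr(Q^2)-(\tr Q)^2+C|Q-Q^T|^2+C\big(\tr Q+(p-2)Q\xi\cdot\xi\big)^2
\end{equation}
for every $d\times d$ matrix $Q$ and every $\xi\in\R^d$ with $|\xi|\le1$.
\end{lemma}

\noindent{\bf Proof}. By homogeneity and compactness, it suffices to show that
$|Q|^2>(\tr Q)^2$ whenever $Q\ne0$ is symmetric and
$\tr Q+(p-2)Q\xi\cdot\xi=0$. Write $\xi=|\xi|e$ with $|e|=1$, and set
$\gamma=(p-2)|\xi|^2$ and $a=Qe\cdot e$. Then $\tr Q=-\gamma a$, and the claim
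is obvious if $a=0$. In any case, $|Q|^2\ge a^2+\frac{(\tr Q-a)^2}{d-1}$,
whence
$$
|Q|^2-(\tr Q)^2\ge\frac{(1+\gamma)\big(d-(d-2)\gamma\big)}{d-1}\,a^2 .
$$
The coefficient of $a^2$ is positive, since $p>1$ and \eqref{range} holds. \qed

\noindent{\bf Proof of Theorem \ref{apriori}}. Part (i). Set $\omega=w/G$. This
function is smooth and positive, and $\omega\le C$ by \eqref{el1}. Given
$q\ge p$ and a nonnegative function $\eta\in C^1_0(B_{2R})$, let $m=q-p$ and
$$
J=\int\big(\eta^2+|\nabla\eta|^2\big)\,\omega^{p-2}G^q\,dx
=\int\big(\eta^2+|\nabla\eta|^2\big)\,w^{p-2}G^{m+2}\,dx .
$$

\noindent\emph{Step 1}. We prove the Caccioppoli inequality
\begin{equation}\label{cacc}
\int\eta^2w^{p-2}G^mH^2\,dx\le Cq\,J .
\end{equation}
Let $Z_{kj}=[\partial_k,Y_j]$. Testing \eqref{reg} with $\partial_k\varphi$ and
integrating by parts give
\begin{equation}\label{diffeq}
\int\partial_kV\cdot Y\varphi\,dx=\int\varphi\,\dv(V_jZ_{kj})\,dx
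\end{equation}
for $\varphi\in C^\infty_0(B_{2R})$, and hence for $\varphi\in C^1_0(B_{2R})$.
By \eqref{el2}, $|\dv(V_jZ_{kj})|\le Cw^{p-2}(H+G)$. By \eqref{chain},
$\partial_kV=w^{p-2}A(Y\partial_kv+E_k)$, where $E_k=(Z_{kj}v)_j$ satisfies
$|E_k|\le CG$. Choose $\varphi=\eta^2G^m\partial_kv$ in \eqref{diffeq}, and sum
over $k$. Since $\partial_kv\,Y\partial_kv=G\,YG$, we get
\begin{multline*}
\lambda\int\eta^2w^{p-2}G^m\big(H^2+m|YG|^2\big)\,dx\\
\le C\int w^{p-2}G^{m+1}
\Big[\big(\eta^2+\eta|\nabla\eta|\big)(H+G)+m\,\eta^2|YG|\Big]\,dx .
\end{multline*}
Young's inequality yields \eqref{cacc}.

\smallskip\noindent\emph{Step 2}. We show that the exponent of $\omega$ can be
lowered:
\begin{equation}\label{hardy}
\int\eta^2\,\omega^{p-2-\delta}G^q\,dx\le Cq^3J .
\end{equation}
Multiply \eqref{point} by $\varphi^2$, with $\varphi\in C^1_0(B_{2R})$, and
integrate by parts. As $|F|\le\Lambda w^{p-1}|P|$, Young's inequality implies
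that
\begin{equation}\label{hardy0}
\int w^{p-2-\delta}|P|^2\varphi^2\,dx\le
C\int w^{p-\delta}|Y\varphi|^2\,dx+C\int w^{p-1-\delta}(H+G)\varphi^2\,dx .
\end{equation}
Take $\varphi=\eta\,G^{\frac{m+\delta}2}$. Since $w\le CG$ and $\delta<1$,
\begin{align*}
w^{p-\delta}|Y\varphi|^2&\le
Cw^{p-2}\big(|\nabla\eta|^2G^{m+2}+q^2\eta^2G^mH^2\big),\\
w^{p-1-\delta}(H+G)\varphi^2&\le C\eta^2w^{p-2}G^{m+1}(H+G).
\end{align*}
Hence, by \eqref{cacc}, the right-hand side of \eqref{hardy0} does not exceed
$Cq^3J$. On the other hand, \eqref{el3} and the bound $\omega\le C$ ensure that
$$
\eta^2\omega^{p-2-\delta}G^q=w^{p-2-\delta}G^2\varphi^2
\le Cw^{p-2-\delta}|P|^2\varphi^2+C\eta^2\omega^{p-2}G^q .
$$
Inequality \eqref{hardy} follows.

\smallskip\noindent\emph{Step 3}. We derive a reverse H\"older inequality for
the measure $d\nu=\omega^{p-2}dx$. Let $\psi=\eta\,w^{\frac p2}G^{\frac m2}$,
so that $\psi^2=\eta^2\omega^pG^q$. By \eqref{el1} and \eqref{el2},
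$$
|Y\psi|^2+\psi^2\le
C\big(\eta^2+|\nabla\eta|^2\big)w^{p-2}G^{m+2}+Cq^2\eta^2w^{p-2}G^mH^2 .
$$
Thus Lemma \ref{sobolev} and \eqref{cacc} give
\begin{equation}\label{sob1}
\int\big(\eta^2\omega^pG^q\big)^\chi\,dx\le\big(Cq^3J\big)^\chi .
\end{equation}
The exponent of $\omega$ is smaller than $p-2$ in \eqref{hardy}, and larger
than $p-2$ in \eqref{sob1}. Set
$$
\theta=\frac\delta{p\chi-p+2+\delta}\in(0,1),\qquad
\kappa=1-\theta+\theta\chi>1 .
$$
Then $(1-\theta)(p-2-\delta)+\theta p\chi=p-2$, and therefore
$$
\eta^{2\kappa}\omega^{p-2}G^{q\kappa}
=\big(\eta^2\omega^{p-2-\delta}G^q\big)^{1-\theta}
\big(\eta^2\omega^pG^q\big)^{\chi\theta}.
$$
H\"older's inequality, \eqref{hardy} and \eqref{sob1} imply that
\begin{equation}\label{reverse}
\bigg(\int\eta^{2\kappa}G^{q\kappa}\,d\nu\bigg)^{\frac1\kappa}\le
Cq^3\int\big(\eta^2+|\nabla\eta|^2\big)G^q\,d\nu\qquad\hbox{for $q\ge p$.}
\end{equation}
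Let $q_i=p\kappa^i$ and $r_i=\frac32R+2^{-i-2}R$ for $i\ge0$. With the usual
cut-off functions, \eqref{reverse} gives
$$
\|G\|_{L^{q_{i+1}}(B_{r_{i+1}},\nu)}\le
\big(C4^iq_i^3\big)^{\frac1{q_i}}\|G\|_{L^{q_i}(B_{r_i},\nu)} .
$$
The product of these constants converges. Since $\nu$ has a positive continuous
density, $\|G\|_{L^q(B_{3R/2},\nu)}$ tends to $\sup_{B_{3R/2}}G$ as
$q\to\infty$. Combining the resulting bound with \eqref{cacc} for $q=p$, we
obtain
\begin{equation}\label{moser}
\sup_{B_{3R/2}}G^p+\int_{B_{3R/2}}w^{p-2}H^2\,dx\le
C\int_{B_{7R/4}}\omega^{p-2}G^p\,dx .
\end{equation}

\noindent\emph{Step 4}. It remains to estimate the last integral. Fix
$\zeta\in C^\infty_0(B_{2R})$ with $0\le\zeta\le1$ and $\zeta=1$ in
$B_{7R/4}$. Set
$$
K=\int\zeta^{\frac4\delta}\,\omega^{p-2}G^p\,dx<\infty .
$$
For $q=p$ and $\eta=\zeta^{1+\frac2\delta}$ one has that $J\le CK$. Moreover,
$$
\zeta^{\frac4\delta}\omega^{p-2}G^p
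=\big(\eta^2\omega^{p-2-\delta}G^p\big)^{\frac2{2+\delta}}
\big(w^p\big)^{\frac\delta{2+\delta}} .
$$
By H\"older's inequality and \eqref{hardy},
$$
K\le CK^{\frac2{2+\delta}}
\bigg(\int_{B_{2R}}w^p\,dx\bigg)^{\frac\delta{2+\delta}} .
$$
Hence $K\le C\int_{B_{2R}}w^p\,dx$, and \eqref{ap1} follows from \eqref{moser}.

\smallskip\noindent
Part (ii). By \eqref{chain}, equation \eqref{reg} can be written as
$$
\tr P+(p-2)w^{-2}PU\cdot U=-b_jU_j .
$$
Let $Q=X^2v$, the upper left $d\times d$ block of $P$. Every other entry of $P$
has the form $\ep\,\partial_kU_j$ or $\ep\,Y_i\partial_kv$, and so is bounded
by $C\ep(H+G)$. Thus, with $\xi=Xv/w$,
$$
\big|\tr Q+(p-2)Q\xi\cdot\xi\big|\le C(G+\ep H).
$$
Since $|Q-Q^T|\le CG$, Lemma \ref{cordes} tells us that
\begin{equation}\label{cord1}
c|Q|^2\le\tr(Q^2)-(\tr Q)^2+C\big(G^2+\ep^2H^2\big).
\end{equation}
In the rest of the proof, indices range from $1$ to $d$. We have that
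$$
X_i\big(U_jX_jU_i-U_iX_jU_j\big)=\tr(Q^2)-(\tr Q)^2+U_j[X_i,X_j]U_i ,
$$
and $[X_i,X_j]U_i=X_i[X_i,X_j]v+[[X_i,X_j],X_i]v$. Consequently, on setting
$$
\Phi_i=U_jX_jU_i-U_iX_jU_j-U_j[X_i,X_j]v ,
$$
we obtain
$$
\tr(Q^2)-(\tr Q)^2=X_i\Phi_i+Q_{ij}[X_i,X_j]v-U_j[[X_i,X_j],X_i]v .
$$
Both $|\Phi|$ and the last two terms are bounded by $CG(|Q|+G)$. Multiply
\eqref{cord1} by $\eta^2$, where $\eta\in C^\infty_0(B_{3R/2})$, $0\le\eta\le1$
and $\eta=1$ in $B_R$. An integration by parts yields
$$
c\int\eta^2|Q|^2\,dx\le C\int\eta\,G\,|Q|\,dx
+C\int_{B_{3R/2}}\big(G^2+\ep^2H^2\big)\,dx ,
$$
whence \eqref{ap2} follows via Young's inequality. \qed

\section{Local estimates}\label{local}

A function $u\in L^p_{\rm loc}(\Omega)$ is called a weak solution to \eqref{eq}
if its distributional derivatives $X_ju$ belong to $L^p_{\rm loc}(\Omega)$ and
\begin{equation}\label{weak}
\int_\Omega|Xu|^{p-2}Xu\cdot X\varphi\,dx=0\qquad
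\hbox{for every $\varphi\in C^\infty_0(\Omega)$.}
\end{equation}

\noindent{\bf Proof of Theorem \ref{lip}}. Write $B=B_{2R}$, and let
$\|\cdot\|_p$ be the norm in $L^p(B)$. By Friedrichs' lemma \cite{Fr}, the
mollifications $g_i\in C^\infty(\overline B)$ of $u$ satisfy $Xg_i\to Xu$ in
$L^p(B)$. Choose $\mu_i\to0^+$ in such a way that $\ep_i=\mu_i^p$ fulfills
$\ep_i\|\nabla g_i\|_p\to0$. Let $v_i$ be the minimizer of
$$
\int_B\big(\mu_i^2+|Xv|^2+\ep_i^2|\nabla v|^2\big)^{\frac p2}\,dx
$$
in $g_i+W^{1,p}_0(B)$, where $W^{1,p}_0(B)$ is the ordinary Sobolev space. For
each $i$, this is a nondegenerate functional with $p$-growth and smooth
coefficients. By the classical theory \cite{LU,To}, $v_i\in C^\infty(B)$, and
$v_i$ solves \eqref{reg} with $\mu=\mu_i$. Denote by $w_i$, $G_i$, $H_i$ the
corresponding functions in \eqref{notation}. Comparison with $g_i$ shows that
\begin{equation}\label{energy}
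\limsup_{i\to\infty}\|Xv_i\|_p\le\limsup_{i\to\infty}\|w_i\|_p\le\|Xu\|_p .
\end{equation}
By density, $v_i-g_i$ is admissible in \eqref{weak}. Hence
$$
\int_B|Xu|^{p-2}Xu\cdot Xv_i\,dx=\int_B|Xu|^{p-2}Xu\cdot Xg_i\,dx
\to\|Xu\|_p^p .
$$
H\"older's inequality then gives $\liminf_i\|Xv_i+Xu\|_p\ge2\|Xu\|_p$. In view
of \eqref{energy} and of the uniform convexity of $L^p$, we deduce that
$Xv_i\to Xu$ in $L^p(B)$. Therefore $X^2v_i\to X^2u$ in the sense of
distributions in $B$. By \eqref{span}, $\nabla v_i\to\nabla u$ in the same
sense. Finally, \eqref{ap1} and \eqref{energy} imply that
\begin{equation}\label{limG}
\limsup_{i\to\infty}\ \sup_{B_{3R/2}}G_i\le C\|Xu\|_p .
\end{equation}
Thus $\nabla u\in L^\infty(B_R)$, and \eqref{lip1} holds. \qed

\noindent{\bf Proof of Theorem \ref{second}}. Let $v_i$ be as above. By
\eqref{ap1} and \eqref{energy}, the integrals
$\int_{B_{3R/2}}w_i^{p-2}H_i^2\,dx$ are bounded. If $p\ge2$, then
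$w_i^{p-2}\ge\mu_i^{p-2}$, and $\ep_i^2\mu_i^{2-p}=\mu_i^{p+2}\to0$. If $p<2$,
then $w_i^{p-2}$ is bounded away from zero in $B_{3R/2}$, uniformly in $i$, by
\eqref{el1} and \eqref{limG}. In both cases,
$$
\ep_i^2\int_{B_{3R/2}}H_i^2\,dx\to0 .
$$
From \eqref{ap2} and \eqref{limG} we infer that
$\limsup_i\|X^2v_i\|_{L^2(B_R)}\le C\|Xu\|_p$. Since $X^2v_i\to X^2u$ in the
sense of distributions, \eqref{second1} follows. \qed

\noindent{\bf Proof of Corollary \ref{carnot}}. By a left translation and a
dilation, we may assume that $r=1$ and that the balls are centered at the
identity. Cover $\overline{D_1}$ by finitely many Euclidean balls whose doubles
are compactly contained in $D_2$. Then \eqref{carnot1} follows from
\eqref{lip1}. Next, let $u$ be $p$-harmonic in $\mathbb G$. Test \eqref{weak}
with $\eta^pu$, where $\eta$ is supported in $D_{4r}$, equals $1$ in $D_{2r}$
and satisfies $|X\eta|\le C/r$. This gives
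$\int_{D_{2r}}|Xu|^p\,dx\le Cr^{-p}\int_{D_{4r}}|u|^p\,dx$. Hence, by
\eqref{carnot1}, $\|Tu\|_{L^\infty(D_r)}\le Cr^{-2}\sup_{D_{4r}}|u|$, and the
last assertion follows on letting $r\to\infty$. \qed

\section{A counterexample}\label{example}

In the coordinates $(x,y,s)$, with $s=t+\frac{xy}2$, the fields \eqref{heis}
become $X_1=\partial_x$, $X_2=\partial_y+x\partial_s$ and $T=\partial_s$. This
change of variables preserves the volume. On integrating test functions in $y$,
one sees that a function $u(x,s)$ is $p$-harmonic in $\{|x|<1\}\subset\He^1$
provided that it is $p$-harmonic in the strip $S=(-1,1)\times\R$ with respect
to the Grushin fields
\begin{equation}\label{grushin}
X_1=\partial_x,\qquad X_2=x\,\partial_s .
\end{equation}
The latter satisfy \eqref{step2}, and $X$ refers to them from now on.

The example is a perturbation of the solution $2s$, whose horizontal gradient
vanishes on the line $\{x=0\}$. For $p\ge3$, the linearized operator does not
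couple the two sides of this line. As a result, a difference between the values
of $u_s$ on the two sides decays more slowly than any power of the distance
from the origin.

\medskip
\noindent{\bf Proof of Theorem \ref{counter}}. \emph{Step 1}. We construct the
solution. Let $S_0=(-1,1)\times(0,2\pi)$. Let $\mathcal W$ be the space of the
functions $\phi$ in $S$ which are $2\pi$-periodic in $s$ and satisfy
$\phi,X\phi\in L^p(S_0)$. They are absolutely continuous in $x$ for a.e.\ $s$,
and thus have traces on $\{x=\pm1\}$. Denote by $\mathcal W_0$ the subspace of
functions with vanishing traces. Let $u$ minimize $\int_{S_0}|Xu|^p\,dx\,ds$
among the functions such that
$$
u-2s\in\mathcal W,\qquad u(\pm1,s)=2s\pm\sin s .
$$
The minimizer exists and is unique, by the Poincar\'e inequality in the
variable $x$ and by strict convexity. In particular, it is odd in $s$. It
satisfies
\begin{equation}\label{EL}
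\int_{S_0}|Xu|^{p-2}Xu\cdot X\varphi\,dx\,ds=0\qquad
\hbox{for every $\varphi\in\mathcal W_0$.}
\end{equation}
By periodization of test functions, $u$ is $p$-harmonic in $S$. Hence it is
locally Lipschitz continuous, by Theorem \ref{lip}.

We shall use the following comparison principle. Suppose that $u_1$ and $u_2$
satisfy \eqref{EL}, that $\varphi\in\mathcal W_0$, and that at almost every
point either $X\varphi=X(u_1-u_2)$ or $X\varphi=0$. Then $X\varphi=0$, by the
strict monotonicity of the map $\mathcal A(\xi)=|\xi|^{p-2}\xi$, and so
$\varphi=0$.

Given $\ell>0$, the function $u^\ell(x,s)=u(x,s+\ell)$ satisfies \eqref{EL},
and the traces of $u^\ell-u$ lie between $\ell$ and $3\ell$. Choosing
$\varphi=(u^\ell-u-3\ell)_+$ and $\varphi=(u+\ell-u^\ell)_+$ shows that
\begin{equation}\label{mono}
1\le u_s\le3\qquad\hbox{a.e. in $S$.}
\end{equation}
In $\{x\ne0\}$, equation \eqref{eq} is a $p$-Laplace equation with smooth
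elliptic coefficients, and $Xu$ does not vanish, by \eqref{mono}. The interior
$C^{1,\alpha}$ estimates \cite{To} and Schauder theory ensure that $u$ is
smooth there. The same argument applies, uniformly in $r\in(0,1]$, to the
solutions
$$
u_r(x,s)=r^{-2}u(rx,r^2s),
$$
since $1\le\partial_su_r\le3$ and $|u_r|\le3|s|$. Thus, on every compact subset
of $\{x\ne0\}$, all derivatives of $u_r$ are bounded as $r\to0^+$.

\smallskip\noindent\emph{Step 2}. We compare $u$ with its reflection
$u^*(x,s)=u(-x,s)$, which also satisfies \eqref{EL}. The function $z=u-u^*$ is
periodic and odd in $s$. It vanishes for $x=0$ and for $s\in\pi\mathbb Z$, and
its trace on $\{x=1\}$ is $2\sin s$. Let $\mathcal Q=(0,1)\times(0,\pi)$. The
periodic function which equals $(u^*-u)_+$ in $\mathcal Q$, and $0$ in the rest
of $S_0$, belongs to $\mathcal W_0$. Hence $z\ge0$ in $\mathcal Q$, and $z$
does not vanish identically there.

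Set $z_r=u_r-u_r^*$. For $0<x<1/r$, this function solves the linear elliptic
equation $L_rz_r=0$, where
$$
L_r\phi=X_i\big(a^r_{ij}X_j\phi\big),\qquad
a^r=\int_0^1D\mathcal A\big(\tau Xu_r+(1-\tau)Xu_r^*\big)\,d\tau .
$$
The coefficients are smooth, because $X_2u_r\ge x$ and $X_2u_r^*\ge x$. As
$u_r$ is odd in $s$, the diagonal entries of $a^r$ are even in $s$ and the
other ones are odd. Therefore $L_r$ maps odd functions of $s$ into odd
functions of $s$. The strong maximum principle and Hopf's lemma
\cite[Chapter 3]{GT} imply that $z>0$ in $\mathcal Q$ and $z_s(x,0)>0$ for
$0<x<1$. Consequently,
\begin{equation}\label{M}
0<M(r):=\inf_{0<s\le3r^2}\frac{z(r,s)}s\le u_s(r,0)-u_s(-r,0)\qquad
\hbox{for $0<r<1$.}
\end{equation}

\noindent\emph{Step 3}. Assume, by contradiction, that $u_s$ is H\"older
continuous near the origin, with some exponent $\alpha>0$. Then \eqref{M} gives
\begin{equation}\label{upper}
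M(r)\le C_0\,r^\alpha\qquad\hbox{for small $r$,}
\end{equation}
for some constant $C_0$. Moreover, $u_r$ and $u_r^*$ converge locally uniformly
to $\tau_0s$ as $r\to0^+$, where $\tau_0=u_s(0,0)\ge1$. By Step 1, all
derivatives converge locally uniformly in $\{x>0\}$. Hence the coefficients of
$L_r$ converge in the same sense to those of $\tau_0^{p-2}L$, where
$$
L\phi=\partial_x\big(x^{p-2}\phi_x\big)+(p-1)x^p\phi_{ss}.
$$

Fix $\vartheta\in(0,\frac12)$ such that $\vartheta^\alpha<\frac18$. Define
$k(x)=x^{3-p}$ if $p>3$, and $k(x)=\log\frac1x$ if $p=3$. Then
$(x^{p-2}k')'=0$, $k>0$ in $(0,1)$, and $k(x)\to\infty$ as $x\to0^+$. The last
property is where the assumption $p\ge3$ is used. Set
$$
h(x)=1+2x^2-\frac{k(x)}{4k(\vartheta)},\qquad
\psi(x,s)=h(x)\sin s-\frac s4 .
$$
We have that $h\le3$ in $(0,1]$, that $h(\vartheta)\ge\frac34$, and that
$h(x_0)\le0$ for some $x_0\in(0,\vartheta)$. In the rectangle
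$\mathcal R=[x_0,1]\times[0,3]$,
$$
L\psi=(p-1)x^{p-2}\big(4-x^2h(x)\big)\sin s\ge c_0\,s
$$
for some $c_0>0$. The function $L_r\psi-\tau_0^{p-2}L\psi$ vanishes for $s=0$,
being odd in $s$, and tends to $0$ in $C^1(\mathcal R)$. Thus there exists
$r_0\in(0,1)$ such that $L_r\psi\ge0$ in $\mathcal R$ for $0<r\le r_0$.

On the sides $\{s=0\}$, $\{s=3\}$ and $\{x=x_0\}$ of $\mathcal R$ one has that
$\psi\le0\le z_r$; note that $3\sin3<\frac34$. On the side $\{x=1\}$ one has
that $\psi\le3s$ and $z_r\ge M(r)s$. By the maximum principle,
$$
z_r\ge\tfrac13M(r)\,\psi\qquad\hbox{in $\mathcal R$.}
$$
If $0<s\le3\vartheta^2$, then $\sin s\ge\frac56s$, whence
$\psi(\vartheta,s)\ge\frac38s$ and $z_r(\vartheta,s)\ge\frac18M(r)s$. In terms
of $z$, this means that
$$
M(\vartheta r)\ge\tfrac18M(r)\qquad\hbox{for $0<r\le r_0$.}
$$
Therefore $M(\vartheta^jr_0)\ge8^{-j}M(r_0)$ for every $j\in\mathbb N$. Since
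$M(r_0)>0$ and $\vartheta^\alpha<\frac18$, this contradicts \eqref{upper}.

The function $u\big(x,t+\frac{xy}2\big)$ thus has the required properties. \qed

\end{document}
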